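\documentclass[11pt]{article}

\usepackage[letterpaper, hmargin=1in, top=1in, bottom=1.1in]{geometry}
\usepackage{titlesec}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection.}{.5em}{}[.]
\titlespacing{\subsection}{0pt}{2ex plus .1ex minus .2ex}{.8em}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\usepackage{cite}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\bb}{\mathbb}
\renewcommand{\cal}{\mathcal}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\deq}{:=}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\col}{\mathrm{col}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\qq}[1]{[\![{#1}]\!]}
\DeclareMathOperator{\diag}{diag}
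\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator*{\avg}{avg}

\title{\bf \Large Gaussian eigenvectors of the SYK model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Sachdev--Ye--Kitaev model at a fixed even interaction order $q\geq4$. We prove that its eigenvectors of nonzero energy density, including the ground state, have asymptotically independent Gaussian entries in the occupation basis. In particular, they obey the Porter--Thomas law. We also prove a form of quantum unique ergodicity for all eigenvectors simultaneously. Both statements are false in the integrable case $q=2$.
\end{abstract}

\section{Introduction}

Fix an even integer $q\geq4$, and let $N$ be a large even integer. Write $\qq N\deq\{1,\dots,N\}$ and $L\deq2^{N/2}$, and let $\psi_1,\dots,\psi_N\in\bb C^{L\times L}$ be Hermitian with $\psi_i\psi_j+\psi_j\psi_i=2\delta_{ij}$. For $S=\{i_1<\dots<i_k\}$, set $\psi_S\deq\psi_{i_1}\cdots\psi_{i_k}$, and let $\Psi_S\deq\ii^{k(k-1)/2}\psi_S$, which is Hermitian. The Sachdev--Ye--Kitaev (SYK) model \cite{SY93,K15} is
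\[
H=\varkappa\sum_{A\subset\qq N,\,|A|=q}J_A\Psi_A\,,\qquad \varkappa^2\deq\frac{(q-1)!}{4N^{q-1}}\,,
\]
with i.i.d.\ standard Gaussian couplings $J_A$. In this normalization $\|H\|$ is of order $N$. The free energy and the spectral edge were determined in \cite{H26a}, which also surveys the literature.

The model is a standard example of many-body quantum chaos, so its eigenvectors should resemble those of a random matrix. Their entries should be Gaussian, as in the predictions of Porter--Thomas \cite{PT56} and Berry \cite{B77} and the theorem of Bourgade--Yau \cite{BY17} on Wigner matrices. They should also look thermal to local observables; see \cite{SV17,HM19} for numerical evidence. What has been proved about the entries concerns their size. Benigni--Cipolloni \cite{BC26} gave the first delocalization bound, and He \cite{H26b} obtained the bound $L^{-1/2}\e^{O(\sqrt{N\log N})}$ in every deterministic direction. He's argument uses the rotation invariance of $H$, and it applies equally to the integrable model $q=2$. It therefore leaves open whether the interaction makes the eigenvectors chaotic.

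In this paper we identify the law of the entries. The occupation basis $(e_z)$, $z\in\{-1,1\}^{N/2}$, is defined by $\ii\psi_{2j-1}\psi_{2j}e_z=z_je_z$. The parity of $e_z$ is $\prod_jz_j$, and $H$ preserves the two parity sectors, each of dimension $D\deq L/2$. Fix a sector, and let $\cal Z$ be the corresponding set of $z$. Let $\lambda_1\leq\dots\leq\lambda_D$ be the eigenvalues of $H$ in this sector. Let $u_1,\dots,u_D$ be the corresponding orthonormal eigenvectors, chosen uniformly at random within each eigenspace. Our main result is the following.

\begin{theorem}\label{thm:main}
Fix $\epsilon>0$ and $m,n\geq1$. Let $\alpha_1,\dots,\alpha_n\in\qq D$ be distinct deterministic indices such that, for each $\alpha$ among them,
\begin{equation}\label{energy}
\lim_{N\to\infty}\bb P\big(|\lambda_\alpha|\geq\epsilon N\big)=1\,.
\end{equation}
Let $z_1,\dots,z_m\in\cal Z$ be deterministic, with $z_k\neq\pm z_{k'}$ for $k\neq k'$. Then
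\[
\Big(\sqrt D\,\langle e_{z_k},u_{\alpha_l}\rangle\Big)_{k\in\qq m,\,l\in\qq n}
\]
converges in distribution to an array of independent standard complex Gaussian random variables.
\end{theorem}

\begin{corollary}\label{cor:PT}
Let $\alpha$ satisfy \eqref{energy}. Then, in probability,
\[
\frac1D\sum_{z\in\cal Z}\delta_{D|\langle e_z,u_\alpha\rangle|^2}\longrightarrow\e^{-x}\mathbf 1_{x\geq0}\,\dd x\quad\mbox{weakly},\qquad\mbox{and}\qquad D\sum_{z\in\cal Z}|\langle e_z,u_\alpha\rangle|^4\longrightarrow2\,.
\]
\end{corollary}

Thus the Porter--Thomas law holds, and the inverse participation ratio is asymptotically that of a uniformly random unit vector. The pairs $z,-z$ are excluded because time reversal can relate the two entries. Condition \eqref{energy} rules out only infinite temperature. For any fixed $\delta>0$, it holds with some $\epsilon>0$ for the lowest and the highest $D^{1-\delta}$ eigenvalues, and in particular for the ground state.\footnote{By \cite[Theorem 1.1]{H26a} and Gaussian concentration, $N^{-1}\log(L^{-1}\tr\e^{\pm\beta H})$ converges in probability to a positive number for every $\beta>0$. As $\|H\|=O(N)$, a fraction at least $\e^{-O(\beta N)}$ of the spectrum lies beyond $\pm\epsilon N$, for some $\epsilon=\epsilon(\beta)>0$. The spectra of the two sectors differ by at most $\|[H,\psi_1]\|$, which is $O(\sqrt N)$ by Lemma \ref{lem:short}.}

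The proof rests on a second result, which has no restriction on the energy. For unit vectors $a,b$, define
\[
W_k(a,b)\deq\sum_{|S|=k}|\langle a,\Psi_Sb\rangle|^2\,.
\]
For fixed even $k$, the bound $W_k=O(N^{k/2})$ holds for all vectors \cite{ACKK25,BC26}, and this order is attained by free-fermion states.

\begin{theorem}\label{thm:que}
Fix $\delta>0$ and an even $k\geq2$. With probability $1-o(1)$, every unit eigenvector $u$ of $H$ satisfies $W_k(v,u)\leq\delta N^{k/2}$ for all unit vectors $v$.
\end{theorem}

For $k=2$, this says that in every eigenvector all but $o(N)$ eigenvalues of the one-particle density matrix are $1/2+o(1)$. In other words, no eigenvector can be told apart from the infinite-temperature state by the mean of an extensive quadratic observable, even one chosen after seeing $H$ and the eigenvector.

Both theorems fail for $q=2$. There each $u_\alpha$ is a uniformly random free-fermion state, so $W_2(u_\alpha,u_\alpha)=N/2$. Revealing the occupation numbers one at a time shows that $D|\langle e_z,u_\alpha\rangle|^2$ has the law of $\prod_{j=2}^{N/2}(1+x_j)$, where the $x_j$ are independent and $x_j$ is a coordinate of a uniform point of $\bb S^{2j-2}$. This product tends to zero in probability, and its second moment is of order $\sqrt N$.

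Our method gives no rate of convergence. It also leaves Theorem \ref{thm:main} open for arbitrary deterministic directions, and at the centre of the spectrum $|\lambda_\alpha|=o(N)$, where most eigenvalues lie.

For the proof, we use rotation invariance as in \cite{H26b}, together with Stein's method on the spin group. This reduces Theorem \ref{thm:main} to showing that the weights $W_k$ of an eigenvector are much smaller than those of a free-fermion state. For bounded $k$ this is Theorem \ref{thm:que}, which we prove in Section \ref{sec3} through the dynamics. We show that the retarded Schwinger--Dyson equation holds in operator norm, and hence in every state. We then show that the correlations of any quadratic observable form a Hilbert--Schmidt kernel. Together these facts force the observable to vanish in stationary states. Large $k$ is treated in Section \ref{sec4}, by rotating two copies of the eigenvector into each other. For $q\geq4$ this rotation shifts the energy by a multiple of $\lambda_\alpha$, so the rotated vector is nearly orthogonal to the original one.

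\subsection*{Conventions}
Inner products are antilinear in the first argument. We write $X\lesssim Y$ if $X\leq CY$ with $C$ independent of $N$. The symbol $\avg$ denotes a uniform average, and $\partial_A\deq\partial/\partial J_A$. For a family of matrices, $\|(X_a)_a\|_\col\deq\|\sum_aX_a^*X_a\|^{1/2}$.

\section{Majorana fermions and their dynamics}\label{sec2}

Any two families of $N$ Majorana fermions on $\bb C^L$ are unitarily equivalent. Hence for every $O\in\mathrm O(N)$ there is a unitary $U$ with $U\psi_iU^*=\sum_jO_{ji}\psi_j$. Conjugation by $U$ acts orthogonally on the span of the $\Psi_A$, so that, as in \cite{H26b},
\begin{equation}\label{invariance}
H\overset d=UHU^*\,.
\end{equation}
This applies in particular to the group $\mathrm{Spin}(N)$ generated by the matrices $\e^{t\psi_i\psi_j}$, $i\neq j$, which preserves parity.

Set $\nabla_iY\deq\frac12(\psi_iY-Y\psi_i)$ for even $Y$, and $\nabla_iY\deq\frac12(\psi_iY+Y\psi_i)$ for odd $Y$. On a product of fermions, $\nabla_i$ deletes one factor $\psi_i$ in all possible ways, with signs. For $E=\{i_1<\dots<i_k\}$, let $\nabla_E\deq\nabla_{i_k}\cdots\nabla_{i_1}$. Then $\nabla_E\psi_S$ equals $\psi_E^*\psi_S$ if $E\subset S$, and $0$ otherwise.

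\subsection{Monomials of fixed degree}
For a unit vector $u$, define
\[
\mu_k(u)\deq\sup\Big\{\Big\|\sum_{|S|=k}y_S\psi_Su\Big\|^2:\ \sum_{|S|=k}|y_S|^2=1\Big\}\,.
\]
By duality, $W_k(v,u)\leq\mu_k(u)$. The next lemma uses the anticommutator argument of \cite{C24}.

\begin{lemma}\label{lem:index}
For fixed $k$, we have $\mu_k(u)\lesssim N^{\lfloor k/2\rfloor}$. For even $k\geq2$, we have $\mu_k(u)\lesssim N^{k/2-1}(1+\mu_2(u))$.
\end{lemma}

\begin{proof}
Let $Y=\sum_{|S|=k}y_S\psi_S$. From $kY=\sum_i\psi_i\nabla_iY$ and Cauchy--Schwarz, we get $\mu_k\leq N\mu_{k-1}$. Next, inclusion--exclusion gives
\[
\sum_E(-1)^{|E|}(\nabla_EY)^*\nabla_EY=\sum_{S\cap S'=\emptyset}\overline{y_S}\,y_{S'}\psi_S^*\psi_{S'}\,.
\]
If $k$ is odd, the right side changes sign when $Y$ is replaced by $Y^*$. Adding the two identities, we find
\[
Y^*Y\leq\sum_{|E|\text{ odd}}\big((\nabla_EY)^*\nabla_EY+(\nabla_EY^*)^*\nabla_EY^*\big)\,.
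\]
Thus $\mu_k\lesssim\mu_0+\mu_2+\dots+\mu_{k-1}$ for odd $k$. As $\mu_0=1$, both claims follow by induction.
\end{proof}

\subsection{Short-time bounds}
Write $X(t)\deq\e^{\ii Ht}X\e^{-\ii Ht}$, and let $\psi_i^{(n)}$ be the $n$th derivative of $\psi_i(t)$ at $t=0$. For $i\in A$, we have $\Psi_A=\epsilon_{A,i}\,\ii\psi_i\Psi_{A\setminus i}$ with a sign $\epsilon_{A,i}$, and thus
\begin{equation}\label{eom}
\psi_i^{(1)}=2\varkappa\sum_{A\ni i}\epsilon_{A,i}J_A\Psi_{A\setminus i}\,.
\end{equation}
The two-point function is the operator
\[
G(t,s)\deq\frac1N\sum_i\psi_i(t)\psi_i(s)\,.
\]
To bound these objects we compare them with a classical spin glass. This idea is due to Cai--Zhan--Zlokapa \cite{CZZ26}, who used it for $q=4$ to prove an imaginary-time version of (ii) below with $k=1$.

\begin{lemma}\label{lem:short}
There are constants $C,t_0>0$ and an event $\Omega$ with $\bb P(\Omega^c)\lesssim\e^{-N/2}$, on which $\|H\|\leq CN$ and the following hold for all $|t|,|s|\leq2t_0$.
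\begin{itemize}
\item[(i)] $\|(\psi_i^{(n)})_i\|_\col\leq C^nn!\sqrt N$ for all $n\geq0$.
\item[(ii)] For $k\in\qq q$, the block matrix $(\nabla_E\psi_i(t))_{|E|=k,\,i\in\qq N}$ has norm at most $C$.
\item[(iii)] $\|(\partial_AG(t,s))_A\|_\col\leq CN^{-1/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $n\geq1$ and $0\leq a\leq n$, and let $P$ be one of the block matrices
\[
N^{-1/2}\big(\psi_i^{(n)}\big)_i\,,\qquad\big(\nabla_E\psi_i^{(n)}\big)_{E,i}\,,\qquad N^{-1/2}\Big(\partial_A\sum_i\psi_i^{(a)}\psi_i^{(n-a)}\Big)_A\,,
\]
the first and the last being columns. By Taylor expansion, it suffices to show that $\|H\|\leq CN$ and $\|P\|\leq C^nn!$.

For $x\in\bb R^N$, set $h(x)\deq\varkappa\sum_AJ_A\prod_{i\in A}x_i$ and $x^{(n)}\deq(2\grad h\cdot\grad)^nx$. Let $\widetilde P$ be the scalar matrix obtained from $P$ by replacing $\psi^{(n)}$ with $x^{(n)}$ and $\nabla_i$ with $\partial/\partial x_i$. By \eqref{eom} and the Leibniz rule, $P$ and $\widetilde P$ expand into the same terms, up to phases and the replacement of $\psi_i$ by $x_i$. Every monomial in $J$ has nonnegative expectation. Moreover, if $x$ is uniform on $\{-1,1\}^N$, then $L^{-1}|\tr\psi_{i_1}\cdots\psi_{i_r}|=\bb E\,x_{i_1}\cdots x_{i_r}$. Hence for every integer $p\geq1$,
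\begin{equation}\label{compare}
\bb E\tr(P^*P)^p\leq L\,\bb E\tr(\widetilde P^\top\widetilde P)^p\,.
\end{equation}

The map $2\grad h$ is the restriction to the diagonal of a symmetric $(q-1)$-linear map on $\bb R^N$. Write its norm as $\mathfrak JN^{-(q-2)/2}$. On unit vectors, the associated $q$-linear form is Gaussian with variance $O(\varkappa^2)$. A net argument thus gives $\bb E(1+\mathfrak J)^r\leq C^r$ for $r\leq4N$.

The vector $x^{(n)}$ is a sum of at most $q^nn!$ terms. Each is a composition of $n$ copies of this multilinear map, evaluated at $1+n(q-2)$ copies of $x$. Put $\mathfrak b\deq C^n(1+\mathfrak J)^nn!$. For $|x|=\sqrt N$, we obtain three bounds.
\begin{itemize}
\item We have $|x^{(n)}|\leq\mathfrak b\sqrt N$.
\item For a unit vector $y$, the $k$th derivative of $y\cdot x^{(n)}$ in $x$ has norm at most $\mathfrak bN^{-(k-1)/2}$ as a $k$-linear form. Its Hilbert--Schmidt norm is therefore at most $\mathfrak b$.
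\item The derivative of $x^{(n)}$ in $J$ along a unit vector has norm at most $\mathfrak b$. Indeed, it replaces one copy of the multilinear map by a map of norm $O(\varkappa)$.
\end{itemize}
So $\|\widetilde P\|\leq\mathfrak b$ in all three cases, after increasing $C$. For $n\leq N$, we apply \eqref{compare} with $p=\lceil N/n\rceil$. Markov's inequality gives $\|P\|\leq C^nn!$ with probability at least $1-\e^{-N}$, and we take a union bound. The same argument, with $|h(x)|\lesssim\mathfrak JN$, gives $\|H\|\leq CN$. For $n>N$, the bound on $P$ follows from $\|H\|\leq Cn$ and $n^n\leq\e^nn!$.
\end{proof}

We will often use the following consequence. For $y\in\bb S^{N-1}$, write $\psi(y,t)\deq\sum_iy_i\psi_i(t)$. Let $Z$ be a product of boundedly many factors $\psi(y,t)$ with $|t|\leq t_0$, and let $|s|\leq t_0$. Let $[\psi_j(s),Z]_\pm$ denote the commutator if $Z$ is even, and the anticommutator if $Z$ is odd. By (ii) with $k=1$ and the Leibniz rule, on $\Omega$ we have
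\begin{equation}\label{LR}
\big\|\big([\psi_j(s),Z]_\pm\big)_j\big\|_\col\lesssim1\,.
\end{equation}
The same holds for $Z^*$. By Cauchy--Schwarz, for any contractions $X_j$,
\begin{equation}\label{reorder}
\big\|\avg_j\,[\psi_j(s),Z]_\pm X_j\big\|+\big\|\avg_jX_j[\psi_j(s),Z]_\pm\big\|\lesssim N^{-1/2}\,.
\end{equation}
Thus, inside an average over $j$, we may move $\psi_j(s)$ past factors that do not depend on $j$ as if the fermions anticommuted, with error $O(N^{-1/2})$. The same is true in any orthonormal basis of $\bb R^N$.

\section{Quantum unique ergodicity}\label{sec3}

In this section we prove Theorem \ref{thm:que}. The two estimates below concern short times only, and analyticity will extend them to all times in the limit.

\subsection{The retarded equation in operator norm}
Define the Hermitian operators
\[
R(t,s)\deq\frac{G(t,s)+G(s,t)}2\,,\qquad\Sigma(t,s)\deq\frac{G(t,s)^{q-1}+G(s,t)^{q-1}}2\,,
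\]
and
\[
\Delta(t)\deq R(t,0)-I+\frac12\int_0^t\!\!\int_0^s\big(\Sigma(s,\tau)R(\tau,0)+R(\tau,0)\Sigma(s,\tau)\big)\,\dd\tau\,\dd s\,.
\]
The relation $\Delta=0$ is the integrated form of the retarded Schwinger--Dyson equation of the physics literature \cite{EKSS17}.

\begin{lemma}\label{lem:dyson}
For $|t|\leq t_0$, we have $\bb E\|\Delta(t)\|\lesssim N^{-1/4}$.
\end{lemma}

\begin{proof}
Since $R(t,0)=\avg_i\nabla_i\psi_i(t)$, \eqref{eom} gives
\[
R(t,0)-I=\sum_AJ_AY_A\,,\qquad Y_A\deq\frac{2\varkappa}N\sum_{i\in A}\epsilon_{A,i}\int_0^t\nabla_i\Psi_{A\setminus i}(s)\,\dd s\,.
\]
The $Y_A$ are Hermitian. Duhamel's formula reads $\partial_A\Psi_B(s)=\ii\varkappa\int_0^s[\Psi_A(\tau),\Psi_B(s)]\,\dd\tau$. Together with $2\varkappa^2\binom N{q-1}=\frac12+O(N^{-1})$, it yields
\[
\sum_A\partial_AY_A=-\frac12\int_0^t\!\!\int_0^s\avg_{i,\,|B|=q-1}\nabla_i\big[\psi_i(\tau)\Psi_B(\tau),\Psi_B(s)\big]\,\dd\tau\,\dd s+O(N^{-1})\,.
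\]
On $\Omega$, we apply \eqref{reorder} to the average over $i$. Up to $O(N^{-1/2})$, the integrand becomes
\[
R(\tau,0)\avg_B\big(\Psi_B(\tau)\Psi_B(s)+\Psi_B(s)\Psi_B(\tau)\big)\,.
\]
For any ordering $i_1,\dots,i_{q-1}$ of $B$, we have $\Psi_B(\tau)\Psi_B(s)=\psi_{i_{q-1}}(\tau)\cdots\psi_{i_1}(\tau)\psi_{i_1}(s)\cdots\psi_{i_{q-1}}(s)$. Allowing repeated indices in the average costs $O(N^{-1})$. By \eqref{reorder}, the average of this product is then $G(\tau,s)^{q-1}+O(N^{-1/2})$, and the operators $G$ commute up to the same error. Hence on $\Omega$,
\begin{equation}\label{divergence}
\Delta\equiv\Delta(t)=\sum_A(J_AY_A-\partial_AY_A)+O(N^{-1/2})\,.
\end{equation}
Moreover, \eqref{LR} and Lemma \ref{lem:short}\,(iii) give, on $\Omega$,
\begin{equation}\label{twobounds}
\|(Y_A)_A\|_\col^2\lesssim\varkappa^2N^{-2}N^{q-1}\lesssim N^{-2}\,,\qquad\|(\partial_A\Delta)_A\|_\col^2\lesssim N^{-1}\,.
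\end{equation}

For a matrix $X$, write $\widehat X\deq\diag(X,-X)$. Let $\beta\deq N^{5/4}$ and $\rho\deq\e^{\beta\widehat\Delta}/\tr\e^{\beta\widehat\Delta}$. By the Gibbs variational principle, $\|\Delta\|\leq\tr(\rho\widehat\Delta)+\beta^{-1}\log(2L)$. Gaussian integration by parts gives
\[
\bb E\sum_A\tr\rho\,(J_A\widehat Y_A-\partial_A\widehat Y_A)=\bb E\sum_A\tr\big((\partial_A\rho)\widehat Y_A\big)\,.
\]
The $A$th term on the right is $\beta$ times the Duhamel covariance of $\partial_A\widehat\Delta$ and $\widehat Y_A$ in the state $\rho$. It is thus bounded by $\beta\,(\tr\rho(\partial_A\widehat\Delta)^2)^{1/2}(\tr\rho\widehat Y_A^2)^{1/2}$. By \eqref{twobounds}, the sum over $A$ is $O(\beta N^{-3/2})$ on $\Omega$. Off $\Omega$, all these terms are polynomially bounded in $N$ and $|J|$, so their contribution is negligible. The claim now follows from \eqref{divergence}.
\end{proof}

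\subsection{All quadratic observables at once}
Let $\cal M$ be the set of real antisymmetric $N\times N$ matrices of norm at most $1/2$. For a real antisymmetric $M$, set
\[
\Gamma_M(t,s)\deq\frac\ii N\sum_{i,j}M_{ij}\psi_i(t)\psi_j(s)\,,\qquad\mbox{so that}\qquad\Gamma_M(t,s)^*=\Gamma_M(s,t)\,.
\]
A \emph{kernel} is a finitely supported function $F$ on $[-t_0,t_0]^2$ with $F(s,t)=\overline{F(t,s)}$. We write $\Gamma_M(F)\deq\sum_{t,s}F(t,s)\Gamma_M(t,s)$, and we let $Q(F)$ be the Hermitian part of
\[
\sum_{t,s,t',s'}\re F(t,s)\,\re F(t',s')\,G(t,t')G(s,s')\,.
\]

\begin{lemma}\label{lem:uniform}
Fix a kernel $F$. With probability $1-o(1)$, we have $\Gamma_M(F)\leq Q(F)+2$ for all $M\in\cal M$.
\end{lemma}

\begin{proof}
Let $\Phi(J,M)$ be the largest eigenvalue of $\Gamma_M(F)-Q(F)$. Constants may depend on $F$.

\smallskip\noindent\emph{Step 1: a Gaussian $M$.} Let $\mathbf M$ be antisymmetric with $\mathbf M_{ij}=g_{ij}/\sqrt N$ for $i<j$, where the $g_{ij}$ are standard Gaussian and independent of each other and of $J$. Then
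\[
N\Gamma_{\mathbf M}(F)=\frac1{\sqrt N}\sum_{i<j}g_{ij}Z_{ij}\,,\qquad Z_{ij}\deq\ii\sum_{t,s}F(t,s)\big(\psi_i(t)\psi_j(s)-\psi_j(t)\psi_i(s)\big)\,.
\]
The $Z_{ij}$ are Hermitian. On $\Omega$, expanding the square and using \eqref{reorder} gives $\avg_{i,j}Z_{ij}^2=4Q(F)+O(N^{-1/2})$. For deterministic Hermitian $X$ and $Z_a$, Lieb's concavity theorem implies \cite[Corollary 3.3 and Lemma 4.3]{T12}
\[
\bb E\tr\exp\Big(X+\sum_ag_aZ_a\Big)\leq\tr\exp\Big(X+\frac12\sum_aZ_a^2\Big)\,.
\]
Taking $X=-NQ(F)$, we get $\bb E_{\mathbf M}\e^{N\Phi(J,\mathbf M)}\leq L\e^{O(\sqrt N)}$ on $\Omega$. Since $|\Phi|\lesssim1+\|\mathbf M\|$ always, and $\frac12\log2<\frac12$, it follows that $\bb E\Phi(J,\mathbf M)\leq1/2$ for large $N$.

\smallskip\noindent\emph{Step 2: a deterministic $M$.} The function $\phi(M)\deq\bb E_J\Phi(J,M)$ is convex. By \eqref{invariance}, it is invariant under $M\mapsto OMO^\top$ for $O\in\mathrm O(N)$. Let $M_0$ be block diagonal with blocks $\bigl(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\bigr)$. Every antisymmetric matrix is conjugate to a block diagonal one whose blocks are multiples of this block.

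Averaging over permutations of the blocks gives $\phi(\overline mM_0)\leq\phi(\mathbf M)$, where $\overline m$ is the mean singular value of $\mathbf M$. By the semicircle law, $\bb E\overline m\to8/(3\pi)>1/2$. Changing the signs of the blocks shows that every $M\in\cal M$ is a convex combination of conjugates of $(\bb E\overline m)M_0$. Thus $\phi(M)\leq\bb E\phi(\overline mM_0)\leq1/2$. As $\Phi$ is bounded for $M\in\cal M$, the set
\[
\cal G_M\deq\{J\in\Omega:\Phi(J,M)\leq1\}
\]
has probability at least $c>0$, uniformly in $M\in\cal M$.

\smallskip\noindent\emph{Step 3: dependence on the couplings.} Let $J'\in\Omega$, and let $J$ be arbitrary. Write $\psi_i'(t)$ for the evolution with couplings $J'$, and put $v\deq J-J'$. We claim that for $|t|\leq t_0$,
\begin{equation}\label{lipschitz}
\|(\psi_i(t)-\psi_i'(t))_i\|_\col\lesssim N^{-q/4}|v|\,.
\end{equation}
By Duhamel's formula, it suffices to prove the same bound for the column $([V,Y_i])_i$, where $V\deq\varkappa\sum_Av_A\Psi_A$, $Y_i\deq\psi_i'(\tau)$ and $|\tau|\leq t_0$. Moving the factors of $\psi_A$ to the right one at a time gives
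\[
[\psi_A,Y_i]=\sum_{\emptyset\neq E\subset A}\pm2^{|E|}(\nabla_EY_i)\psi_{A\setminus E}\,,
\]
with signs independent of $i$. Take vectors with $\|y\|=1$ and $\sum_i\|\xi_i\|^2=1$, and set $\zeta_E\deq\sum_i(\nabla_EY_i)^*\xi_i$. Each $\nabla_EY_i$ is Hermitian up to a sign that depends only on $|E|$. Hence Lemma \ref{lem:short}\,(ii) gives $\sum_{1\leq|E|\leq q}\|\zeta_E\|^2\lesssim1$. As $|A\setminus E|\leq q-1$, Lemma \ref{lem:index} yields
\[
\Big|\sum_i\langle\xi_i,[V,Y_i]y\rangle\Big|\lesssim\varkappa\sum_{1\leq|E|\leq q}\|\zeta_E\|\,N^{(q-2)/4}\Big(\sum_{A\supset E}v_A^2\Big)^{1/2}\lesssim N^{-q/4}|v|\,.
\]
This proves \eqref{lipschitz}. By Cauchy--Schwarz and $q\geq4$, we deduce that
\begin{equation}\label{philip}
|\Phi(J,M)-\Phi(J',M)|\lesssim N^{-3/2}|J-J'|\,,\qquad M\in\cal M\,.
\end{equation}

\smallskip\noindent\emph{Step 4: union bound.} By Gaussian isoperimetry, $J$ lies within distance $N^{5/4}$ of $\cal G_M$ with probability at least $1-\exp(-N^{5/2}/4)$. In that case $\Phi(J,M)\leq1+O(N^{-1/4})$ by \eqref{philip}. The function $\Phi$ is $O(1)$-Lipschitz in $M$ for the operator norm, and $\cal M$ has an $N^{-1}$-net of size $\e^{O(N^2\log N)}$. A union bound completes the proof.
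\end{proof}

\subsection{Proof of Theorem \ref{thm:que}}
We first show that, in probability,
\begin{equation}\label{goal}
\sup_u\sup_{M\in\cal M}\|\Gamma_M(0,0)u\|\longrightarrow0\,,
\end{equation}
where $u$ ranges over the unit eigenvectors of $H$. Suppose not. By Lemmas \ref{lem:dyson} and \ref{lem:uniform} and a diagonal argument, along a subsequence we can choose $J\in\Omega$, $u$ and $M$ with three properties.
\begin{itemize}
\item $\|\Gamma_M(0,0)u\|\geq\eta$ for a fixed $\eta>0$.
\item $\|\Delta(t)\|\to0$ for every rational $t\in[-t_0,t_0]$.
\item For every kernel $F$ with rational support and values in $\bb Q+\ii\bb Q$, we eventually have $\Gamma_M(F)\leq Q(F)+2$.
\end{itemize}

\smallskip\noindent\emph{Step 1: passing to the limit.} Let $\cal A$ be the $C^*$-algebra of bounded sequences of matrices, modulo the sequences that tend to zero in norm. We regard $G(t,s)$ and $\Gamma(t,s)\equiv\Gamma_M(t,s)$ as elements of $\cal A$. By Lemma \ref{lem:short}\,(i) and unitary invariance, their derivatives of order $(a,b)$ are bounded by $C^{a+b}a!\,b!$ at every point. So they are real-analytic on $\bb R^2$.

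By \eqref{reorder} and the singular value decomposition of $M$, these elements commute with one another when all times are in $[-t_0,t_0]$. By analyticity they commute at all times, and so they generate a commutative unital $C^*$-algebra $\cal B$. Likewise, $\Delta(t)=0$ in $\cal B$ for all $t$. Time evolution acts on $\cal B$ by automorphisms which shift both time arguments. The limit of $\langle u,\cdot\,u\rangle$ along an ultrafilter is a state $\omega$ on $\cal B$. It is invariant under time evolution, since $u$ is an eigenvector.

Let $\chi$ be any character of $\cal B$, and write
\[
g(t,s)\deq\chi(G(t,s))\,,\qquad r(t,s)\deq\re g(t,s)\,,\qquad\gamma(t,s)\deq\chi(\Gamma(t,s))\,.
\]
The kernel $g$ is positive semidefinite and equals $1$ on the diagonal. So $g(t,s)=\langle v(t),v(s)\rangle$ for unit vectors $v(t)$ in a complex Hilbert space $\mathfrak h$. The derivative bounds give $\|v^{(n)}(t)\|\leq C^nn!$, so $v$ is analytic. We also view $\mathfrak h$ as a real Hilbert space $\mathfrak h_{\bb R}$, with inner product $x\cdot y\deq\re\langle x,y\rangle$. Then $r(t,s)=v(t)\cdot v(s)$.

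\smallskip\noindent\emph{Step 2: $\gamma$ is Hilbert--Schmidt.} As positive semidefinite kernels, $g\leq g+\overline g=2r$. The third property above thus gives
\[
\sum_{t,s}F(t,s)\gamma(t,s)\leq4\|F\|_\chi^2+2\,,\qquad\|F\|_\chi\deq\Big\|\sum_{t,s}\re F(t,s)\,v(t)\otimes v(s)\Big\|_{\mathfrak h_{\bb R}\otimes\mathfrak h_{\bb R}}\,.
\]
Rescaling $F$, we get $|\sum F\gamma|\leq6\|F\|_\chi$. Purely imaginary $F$ show that $\gamma$ is real and symmetric. For real $F$, the Riesz theorem gives a symmetric operator $h$ on $\mathfrak h_{\bb R}$ with
\begin{equation}\label{HSform}
\gamma(t,s)=v(t)\cdot h\,v(s)\,,\qquad\|h\|_\HS\leq6\,.
\end{equation}
This holds first for rational times in $[-t_0,t_0]$, and then for all times by analyticity.

\smallskip\noindent\emph{Step 3: $\gamma$ decays off the diagonal.} Shifting and differentiating the relation $\Delta=0$, we get
\[
\partial_tr(t,s)=-\int_s^t\re\big(g(t,\tau)^{q-1}\big)\,r(\tau,s)\,\dd\tau\,.
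\]
We multiply by $2r(t,s)$ and integrate over $t$ from $s$ to $b$. The result is
\[
\Big\|\int_s^br(t,s)\,v(t)^{\otimes(q-1)}\,\dd t\Big\|^2=1-r(b,s)^2\leq1\qquad\mbox{for all }s,b\in\bb R\,.
\]
From now on, time averages are over $[0,T]$. Using the above with $b=0$ and $b=T$, we find
\begin{equation}\label{sumrule}
\Big\|\avg_t\,v(t)\otimes v(t)^{\otimes(q-1)}\Big\|^2=\avg_{s,t}\,r(s,t)\,g(s,t)^{q-1}\leq\frac2T\,,
\end{equation}
where the first tensor factor is taken in the complexification of $\mathfrak h_{\bb R}$.

For finitely supported complex coefficients $a_t$, let $X\deq\sum_ta_t\Gamma(s,t)$. Cauchy--Schwarz in the fermion index gives $X^*X\leq\sum_{t,t'}\overline{a_t}a_{t'}G(t,t')$. Hence $\gamma(s,t)=\langle y_s,v(t)\rangle$ for some $y_s\in\mathfrak h$ with $\|y_s\|\leq1$. Since $\gamma$ is real, we also have $\gamma(s,t)=y_s\cdot v(t)$. Pairing the tensor in \eqref{sumrule} with $y_s\otimes y_s^{\otimes(q-1)}$ gives $\avg_t\gamma(s,t)^q\leq(2/T)^{1/2}$. As $q$ is even, we conclude that
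\begin{equation}\label{offdiag}
\avg_{s,t}\gamma(s,t)^2\leq(2/T)^{1/q}\,.
\end{equation}

\smallskip\noindent\emph{Step 4: the diagonal.} Let $P\deq\avg_tv(t)v(t)^\top$ on $\mathfrak h_{\bb R}$, and let $\Pi$ be its spectral projection onto $[\delta,\infty)$. By \eqref{HSform},
\[
|\gamma(t,t)|\leq\|\Pi h\Pi\|_\HS+2\|h(I-\Pi)v(t)\|\,.
\]
We have $\avg_t\|h(I-\Pi)v(t)\|^2\leq\delta\|h\|_\HS^2$, and
\[
\|\Pi h\Pi\|_\HS^2\leq\delta^{-2}\tr(hPhP)=\delta^{-2}\avg_{s,t}\gamma(s,t)^2\,.
\]
By \eqref{offdiag}, it follows that $\avg_t|\gamma(t,t)|\leq12\sqrt\delta+\delta^{-1}(2/T)^{1/(2q)}$. This holds for every $\chi$, so it bounds the norm of $\avg_t|\Gamma(t,t)|$ in $\cal B$. By the invariance of $\omega$, it also bounds $\omega(|\Gamma(0,0)|)$. Letting $T\to\infty$ and then $\delta\to0$, we get $\omega(\Gamma(0,0)^2)=0$. This contradicts the first property, and \eqref{goal} is proved.

Finally, consider $\sum_{i<j}y_{ij}\psi_i\psi_j$ with real coefficients and $\sum y_{ij}^2=1$. After a rotation it equals $\sum_km_k\psi_{2k-1}\psi_{2k}$ with $\sum m_k^2=1$. The terms with $|m_k|>K/\sqrt N$ have total norm at most $\sqrt N/K$. The others sum to $-\ii K\sqrt N\,\Gamma_M(0,0)$ for some $M\in\cal M$. As $K$ is arbitrary, \eqref{goal} gives $\sup_u\mu_2(u)=o(N)$ in probability. By Lemma \ref{lem:index}, for every fixed $k\geq1$,
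\begin{equation}\label{smallk}
N^{-k/2}\sup_u\mu_k(u)\longrightarrow0\quad\mbox{in probability}\,.
\end{equation}
Since $W_k(v,u)\leq\mu_k(u)$, Theorem \ref{thm:que} follows.\qed

\section{Monomials of large degree}\label{sec4}

We control the weights of large degree through a generating function. For a unit vector $u$ of definite parity, set
\[
f_u(\theta)\deq\sum_kW_k(u,u)\,b_k(\theta)\,,\qquad b_k(\theta)\deq\cos^{N-k}\theta\,\sin^k\theta\,.
\]
Only even $k$ contribute, so $f_u$ is even and nonnegative. The matrices $\psi_i\otimes\psi_i$ commute with one another. Expanding the exponential gives
\begin{equation}\label{beam}
f_u(\theta)=\langle u\otimes u,\cal U_\theta(u\otimes u)\rangle\,,\qquad\cal U_\theta\deq\exp\Big(\ii\theta\sum_i\psi_i\otimes\psi_i\Big)\,.
\end{equation}
In particular $f_u\leq1$. The generator of $\cal U_\theta$ is Bravyi's test for free-fermion states \cite{B05}, for which $f_u\equiv1$. Such overlaps were studied for the SYK model in the physics paper \cite{SZ26}. We begin with a version of the quantum MacWilliams identity \cite{SL97}.

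\begin{lemma}\label{lem:dual}
Let $u,u'$ be unit vectors, each of definite parity, and let $\theta\in[0,\pi/4]$. Then
\[
f_u(\theta)=f_u(\pi/4-\theta)\,,\qquad\sum_kW_k(u',u)\,b_k(\theta)\leq\sqrt{f_u(\theta)f_{u'}(\theta)}\,.
\]
\end{lemma}

\begin{proof}
For even $|E|$, we have
\[
\sum_Sb_{|S|}(\theta)\Psi_S\Psi_E\Psi_S=(\cos\theta+\sin\theta)^{N-|E|}(\cos\theta-\sin\theta)^{|E|}\Psi_E=L\,b_{|E|}(\pi/4-\theta)\Psi_E\,.
\]
Since $uu^*=L^{-1}\sum_{|E|\text{ even}}\langle u,\Psi_Eu\rangle\Psi_E$, it follows that
\[
\sum_kW_k(u',u)\,b_k(\theta)=\sum_Eb_{|E|}(\pi/4-\theta)\langle u,\Psi_Eu\rangle\langle u',\Psi_Eu'\rangle\,.
\]
Taking $u'=u$ proves the first claim, and Cauchy--Schwarz then proves the second.
\end{proof}

\subsection{Rotating the Hamiltonian}
The matrix $\Psi_A\otimes I$ anticommutes with $\psi_i\otimes\psi_i$ for $i\in A$, and commutes with it otherwise. Therefore
\begin{equation}\label{rotate}
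\cal U_\theta^*(H\otimes I)\,\cal U_\theta=\cos^q2\theta\,(H\otimes I)+\sin^q2\theta\,(I\otimes H)+\sum_{j=1}^{q-1}\cos^{q-j}2\theta\,\sin^j2\theta\;V_j\,,
\end{equation}
where
\[
V_j\deq\ii^j\varkappa\sum_AJ_A\sum_{E\subset A,\,|E|=j}\Psi_A\psi_E\otimes\psi_E\,.
\]
We need to know that $V_j$ is much smaller than $N$ on product vectors, including those that depend on $J$.

\begin{lemma}\label{lem:product}
With probability $1-o(1)$, for all unit vectors $a,b$ we have
\[
\|V_1(a\otimes b)\|\lesssim\sqrt N\,,\qquad\|V_j(a\otimes b)\|\leq\sqrt N\log^2N\quad(2\leq j\leq q-1)\,.
\]
\end{lemma}

\begin{proof}
Since $V_1=\frac12\sum_i\psi_i^{(1)}\otimes\psi_i$, we have $\|V_1(a\otimes b)\|^2\leq\mu_1(b)\sum_i\|\psi_i^{(1)}a\|^2$. This is $O(N)$ on $\Omega$.

For general $j$, set $j'\deq q-j$. Let $g=(g_{EB})_{|E|=j,|B|=j'}$ have i.i.d.\ standard complex Gaussian entries, and define
\[
\cal N(g)\deq\sup_{a,b}\Big\|\sum_{E,B}g_{EB}\,\psi_Ba\otimes\psi_Eb\Big\|\,.
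\]
Split $V_j$ into $\binom qj$ sums, according to the position of $E$ in the ordered set $A$. In each sum the coefficients are independent, and their joint law is that of a conditional expectation of $\sqrt2\varkappa g$. By the inequalities of Jensen and Markov, it suffices to prove
\begin{equation}\label{Ngoal}
\bb E\,\cal N(g)^2\lesssim N^q\log^2N\,.
\end{equation}

Let $\cal C_b$ be the Gram matrix of $(\psi_Eb)_{|E|=j}$, and let $\cal C_a'$ be the transposed Gram matrix of $(\psi_Ba)_{|B|=j'}$. Then $\cal N(g)=\sup_{a,b}\|\cal C_b^{1/2}g\,\cal C_a'^{1/2}\|_\HS$. By Lemma \ref{lem:index},
\[
\|\cal C_b\|\lesssim N^{\lfloor j/2\rfloor}\,,\qquad\|\cal C_b\|_\HS^2\lesssim\sum_{l\leq j}N^{j-l}\,W_{2l}(b,b)\lesssim N^j\,.
\]
For $s=2,4,8,\dots$, let $P_s$ be the spectral projection of $\cal C_b$ onto $(s/2,s]$, and let $P_1$ be that onto $[0,1]$. Only $s\lesssim N^{\lfloor j/2\rfloor}$ occur, and the rank of $P_s$ is at most a deterministic integer $r\lesssim N^j/s^2$. Define $P'_{s'}$ from $\cal C_a'$ in the same way. There are $O(\log^2N)$ pairs $(s,s')$, so \eqref{Ngoal} follows from
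\begin{equation}\label{dyadic}
ss'\,\bb E\sup_{a,b}\|P_s\,g\,P'_{s'}\|_\HS^2\lesssim N^q\,.
\end{equation}
By the symmetry between $a$ and $b$, we may assume that $s'N^j\leq sN^{j'}$.

For an $r\times\binom Nj$ contraction $K$, set $\Phi_K\deq\sup_a\|Kg\,P'_{s'}\|_\HS$. This is a $1$-Lipschitz function of $g$. To bound its mean, let $X_l\deq\sum_B\tilde g_{lB}\psi_B$ for $l\in\qq r$, with i.i.d.\ standard complex Gaussian $\tilde g_{lB}$. Since $s'P'_{s'}\leq2\cal C_a'+I$, the unitary invariance of $g$ gives
\[
s'\,\bb E\Phi_K^2\leq2\,\bb E\Big\|\sum_lX_l^*X_l\Big\|+rN^{j'}\,.
\]
All Wick weights are nonnegative, and normalized traces of monomials have modulus at most $1$. Hence
\[
L^{-1}\bb E\tr\Big(\sum_lX_l^*X_l\Big)^N\leq\bb E\Big(\sum_l\Big|\sum_B\tilde g_{lB}\Big|^2\Big)^N\leq\big(N^{j'}(r+N)\big)^N\,,
\]
and so $s'\bb E\Phi_K^2\lesssim N^{j'}(r+N)$. Now $\Phi_K$ is a seminorm in $K$, and the contractions admit a $1/2$-net of size $\e^{O(rN^j)}$ in operator norm. By Gaussian concentration, the left side of \eqref{dyadic} is therefore
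\[
\lesssim sN^{j'}(r+N)+ss'rN^j\,.
\]
Here $sr\lesssim N^j$ and $sN\lesssim N^{\lfloor j/2\rfloor+1}\leq N^j$, while $ss'rN^j\lesssim s'N^{2j}/s\leq N^q$. This proves \eqref{dyadic}.
\end{proof}

\subsection{Decay of the generating function}
The next lemma is the only place where \eqref{energy} is needed.

\begin{lemma}\label{lem:decay}
Fix $\epsilon>0$, and suppose that the bounds of Lemma \ref{lem:product} hold. Let $u$ be a unit eigenvector of definite parity, with eigenvalue $|\lambda|\geq\epsilon N$. Then for $\vartheta\in[\frac12N^{-1/2},\pi/8]$,
\[
\sqrt N\int_\vartheta^{\pi/8}f_u(\theta)\,\dd\theta\lesssim(\vartheta\sqrt N)^{-1/2}+N^{-1/4}\log^2N\,.
\]
\end{lemma}

\begin{proof}
Write $f\equiv f_u$ and $\varphi\deq u\otimes u$. We evaluate $\langle\varphi,(H\otimes I)\,\cal U_\theta\varphi\rangle$ in two ways, directly and by \eqref{rotate}. This gives
\begin{equation}\label{shift}
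\lambda\,\big(1-\cos^q2\theta-\sin^q2\theta\big)f(\theta)=\sum_{j=1}^{q-1}\cos^{q-j}2\theta\,\sin^j2\theta\;\langle\cal U_{-\theta}\varphi,V_j\varphi\rangle\,.
\end{equation}
The bracket on the left would vanish for $q=2$. For $q\geq4$ it is at least $\frac12\sin^24\theta\gtrsim\theta^2$ on $[0,\pi/8]$. Thus $f(\theta)=\sum_j\langle w_j(\theta)\cal U_{-\theta}\varphi,V_j\varphi\rangle$, with real weights satisfying $|w_j(\theta)|\lesssim\theta^{j-2}/N$.

Set $\cal I(\tau)\deq\sqrt N\int_0^\tau f$, and let $\tau\leq\pi/16$. By \eqref{beam} and $f\geq0$,
\[
\Big\|\int_\tau^{2\tau}w_j(\theta)\,\cal U_{-\theta}\varphi\,\dd\theta\Big\|^2=\int_\tau^{2\tau}\!\!\int_\tau^{2\tau}w_j(\theta)w_j(\theta')f(\theta-\theta')\,\dd\theta\,\dd\theta'\lesssim\frac{\tau^{2j-3}}{N^{5/2}}\,\cal I(\tau)\,.
\]
Together with Lemma \ref{lem:product}, this yields
\[
\cal I(2\tau)-\cal I(\tau)\lesssim a(\tau)\sqrt{\cal I(\tau)}\,,\qquad a(\tau)\deq(\tau\sqrt N)^{-1/2}+\tau^{1/2}N^{-1/4}\log^2N\,.
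\]
In particular, $\sqrt{\cal I(2\tau)}-\sqrt{\cal I(\tau)}\lesssim a(\tau)$. The sum of $a(\tau)$ over $\tau=2^{-l}\pi/8\geq\frac14N^{-1/2}$ is bounded, and $\cal I(N^{-1/2})\leq1$. Hence $\cal I(\pi/8)\lesssim1$, and so $\cal I(2\tau)-\cal I(\tau)\lesssim a(\tau)$. Summing over $\tau=2^{-l}\pi/8\geq\vartheta/2$ gives the claim.
\end{proof}

\section{Proof of the main result}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $U$ be Haar distributed on $\mathrm{Spin}(N)$ and independent of $H$ and its eigenvectors. By \eqref{invariance} and our choice of eigenvectors, $(u_\alpha)_\alpha\overset d=(Uu_\alpha)_\alpha$. We condition on $H$ and $(u_\alpha)$, so that only $U$ is random. After discarding an event of probability $o(1)$, we may assume that $|\lambda_{\alpha_l}|\geq\epsilon N$ for all $l$, that the bounds of Lemma \ref{lem:product} hold, and that the convergence \eqref{smallk} holds with a deterministic rate for each $k$. All estimates below are uniform over such realizations.

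Fix complex numbers $c_{kl}$, and set
\[
F(U)\deq\sqrt D\,\re\sum_{k,l}c_{kl}\langle e_{z_k},Uu_{\alpha_l}\rangle\,.
\]
By the Cram\'er--Wold theorem, it suffices to show that $F$ is asymptotically a centred Gaussian of variance $\frac12\sum|c_{kl}|^2$.

\smallskip\noindent\emph{Step 1: the variance.} The complex conjugates of the $\psi_i$ are again Majorana fermions. So there is an antiunitary $\cal T$ that commutes with every $\psi_i$, and hence with $U$. It maps $e_z$ to a multiple of $e_{-z}$. It maps $u_\alpha$ to an eigenvector of definite parity, with eigenvalue $\pm\lambda_\alpha$. Moreover, $\overline{\langle w,Uu\rangle}=\langle\cal Tw,U\cal Tu\rangle$.

The two parity sectors are inequivalent irreducible representations of $\mathrm{Spin}(N)$. With $P_\pm$ denoting the projections onto them, Schur's lemma gives
\[
\bb E\,\langle w,Uu\rangle\overline{\langle w',Uu'\rangle}=\frac1D\sum_\pm\langle w,P_\pm w'\rangle\langle u',P_\pm u\rangle\,.
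\]
Since $e_{z_k}\perp\cal Te_{z_{k'}}$ for all $k,k'$, we get $\bb EF^2=\frac12\sum|c_{kl}|^2$.

\smallskip\noindent\emph{Step 2: Stein's method.} We follow Meckes \cite{M09}. For $i<j$, let $X_{ij}F(U)\deq\frac{\dd}{\dd t}F(\e^{t\psi_i\psi_j}U)|_{t=0}$. Then $X_{ij}^2F=-F$. Integration by parts on the group gives, for smooth $\phi$,
\begin{equation}\label{stein}
\bb E\,F\phi(F)=\bb E\,\Xi\,\phi'(F)\,,\qquad\Xi\deq\avg_{i<j}\,(X_{ij}F)^2\,.
\end{equation}
In particular $\bb E\Xi=\bb EF^2$. Taking $\phi(x)=\e^{\ii tx}$, we see that the characteristic function of $F$ solves the Gaussian differential equation up to an error $|t|\sqrt{\var\Xi}$. It remains to prove that
\begin{equation}\label{var}
\var\Xi\longrightarrow0\,.
\end{equation}

Writing the real part with the help of $\cal T$, we find that $\Xi$ is a linear combination, with bounded coefficients, of boundedly many terms
\begin{equation}\label{term}
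D\avg_{i<j}\,\langle w,\psi_i\psi_jUu\rangle\overline{\langle w',\psi_i\psi_jUu'\rangle}=\frac12\sum_S\kappa_{|S|}\langle w,\Psi_Sw'\rangle\langle u',U^*\Psi_SUu\rangle\,.
\end{equation}
Here $w,w'$ are occupation basis vectors, and $u,u'$ are among the $u_{\alpha_l}$ and $\cal Tu_{\alpha_l}$. To get the identity, we expanded $w'w^*$ in the basis $(\Psi_S)$ and set
\[
\kappa_k\deq\avg_{i<j}\,(-1)^{|S\cap\{i,j\}|}=\frac{(N-2k)^2-N}{N(N-1)}\,,\qquad|S|=k\,.
\]

The span of the $\Psi_S$ with $|S|=k$ is the $k$th exterior power of the defining representation of $\mathrm{SO}(N)$. For $k<N/2$ these representations are irreducible and inequivalent, and degree $N-k$ is equivalent to degree $k$. Degree $N/2$ splits into two further irreducibles of equal dimension. Also, $W_k=W_{N-k}$ for vectors of definite parity. By Schur orthogonality, the variance of \eqref{term} is thus bounded by a constant times
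\begin{equation}\label{sum}
\sum_{k=1}^{N/2}\kappa_k^2\,\frac{W_k(w,w')\,W_k(u',u)}{\binom Nk}\,.
\end{equation}
For any fixed $K$, the terms with $k\leq K$ tend to zero by Lemma \ref{lem:index} and \eqref{smallk}.

\smallskip\noindent\emph{Step 3: the terms with $k>K$.} Define $\theta_k\in(0,\pi/4]$ by $\sin^2\theta_k=k/N$. Then $\kappa_k^2\lesssim\cos^42\theta_k+N^{-2}$, and Stirling's formula gives $\binom Nkb_k(\theta_k)^2\asymp k^{-1/2}$.

Suppose that $w$ and $w'$ differ in $d$ occupation numbers. Then $\sum_kW_k(w,w')x^k=(2x)^d(1+x^2)^{N/2-d}$, and therefore
\[
W_k(w,w')\,b_k(\theta_k)=(\sin2\theta_k)^d\;\bb P\Big(\mathrm{Bin}\big(\tfrac N2-d,\tfrac kN\big)=\tfrac{k-d}2\Big)\,.
\]
If $d\leq N/4$, the probability is $O(k^{-1/2})$. If $d>N/4$, the prefactor is at most $\exp(-\frac N8\cos^22\theta_k)$, and its product with $\kappa_k^2$ is $O(N^{-2})$. In both cases,
\[
\kappa_k^2\,\frac{W_k(w,w')}{\binom Nk}\lesssim\big(\cos^42\theta_k+N^{-3/2}\big)\,b_k(\theta_k)\,.
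\]
On the interval $[\theta_k-\frac12N^{-1/2},\theta_k]$ we have $(\log b_k)''\geq-CN$, and $(\log b_k)'$ vanishes at $\theta_k$. So $b_k(\theta)\gtrsim b_k(\theta_k)$ on this interval. For $k>K$, the interval lies to the right of $\vartheta\deq\frac12\sqrt{K/N}$. By Lemma \ref{lem:dual}, the part of \eqref{sum} with $k>K$ is therefore
\[
\lesssim\sqrt N\int_\vartheta^{\pi/4}\big(\cos^42\theta+N^{-3/2}\big)\big(f_u(\theta)+f_{u'}(\theta)\big)\,\dd\theta\,.
\]
The range $[\pi/4-\vartheta,\pi/4]$ contributes $o(1)$, since $f\leq1$ and $\cos2\theta\leq2\vartheta$ there. By the symmetry in Lemma \ref{lem:dual} and by Lemma \ref{lem:decay}, the remaining range contributes $O(K^{-1/4})+o(1)$. Letting $N\to\infty$ and then $K\to\infty$ proves \eqref{var}, and with it the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:PT}]
We condition as above, and put $\xi_z\deq\sqrt D\langle e_z,Uu_\alpha\rangle$. The preceding proof shows that $(\xi_z,\xi_{z'})$ converges to a pair of independent standard complex Gaussians, uniformly in $z'\neq\pm z$. Chebyshev's inequality then gives the convergence of $D^{-1}\sum_z\phi(|\xi_z|^2)$ for every bounded continuous $\phi$, which is the first claim.

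Taking $\phi(x)=x^3$ in \eqref{stein} gives
\[
\big|\bb EF^4-3(\bb EF^2)^2\big|\leq3\big(\var\Xi\cdot\bb EF^4\big)^{1/2}\,.
\]
By \eqref{var}, the fourth moments of the real and imaginary parts of $\xi_z$ converge to their Gaussian values. Hence $|\xi_z|^4$ is uniformly integrable as $N\to\infty$, uniformly in $z$. The second claim now follows from the first by truncation, as $\int_0^\infty x^2\e^{-x}\,\dd x=2$.
\end{proof}

\end{document}
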